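# On the Complexity of Equivalence for Pebble Transducers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge 1$ and consider two deterministic string transducers with $k$ nested pebbles and $n$ states. We prove that if they are inequivalent, then they differ on an input whose length is $k$-fold exponential in a polynomial in $n$. The number of exponentials is optimal. It follows that equivalence is PSPACE-complete for one pebble, $(k-1)$-EXPSPACE-complete for $k$ pebbles, and TOWER-complete when $k$ is part of the input. This determines the complexity of equivalence for polyregular functions given by pebble transducers.

## 1 Introduction

#### Equivalence of Transducers

Two transducers are *equivalent* if they compute the same partial function on words. Gurari [15] proved in 1982 that equivalence is decidable for deterministic two-way transducers. That problem is PSPACE-complete, like emptiness of two-way automata. Filiot and Reynier [13] proved decidability for copyful streaming string transducers, whose outputs can be exponentially long. For that model, Benedikt et al. [1] obtained an Ackermannian upper bound.

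#### Pebble Transducers

A pebble transducer is a two-way transducer that can mark input positions with a bounded stack of pebbles. The underlying automata were studied by Globerman and Harel [14]. The transducers were introduced for trees by Milo, Suciu and Vianu [19], and studied on words by Engelfriet and Maneth [12]. Bojańczyk [2] named the functions they compute *polyregular* and gave several other descriptions of them. Bojańczyk, Kiefer and Lhote [4] showed that they are exactly the string-to-string MSO interpretations.

#### Deciding Equivalence of Polyregular Functions

Equivalence is decidable for marble transducers, a restriction that can be simulated by streaming string transducers [11]. Douéneau-Tabot [10] deduced decidability for pebble transducers with a unary output alphabet. In 2026, Bojańczyk, Fabiański and Stefański [3] described the general case as the outstanding open problem about polyregular functions, and proved that a higher-order extension is undecidable.

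Equivalence is at least as hard as emptiness of pebble automata, whose complexity was determined by Samuelides and Segoufin [21]. There, each further pebble costs one exponential.

#### Our Contribution

Write $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. We do not count the head as a pebble. Our main result bounds the length of a shortest counterexample to equivalence.

**Theorem 1.** *There is an absolute constant $c$ such that, for all $k\ge1$, any two inequivalent $k$-pebble transducers with at most $n$ states differ on an input of length at most $\exp_k\big((2^kn)^c\big)$.*

The bound does not depend on the alphabets. The number of exponentials cannot be lowered, even for transducers that output a single bit (Appendix A). As a consequence, equivalence has the same complexity as emptiness. Here $0$-EXPSPACE means PSPACE.

**Theorem 2.** *For every fixed $k\ge1$, equivalence of $k$-pebble transducers is $(k-1)$-EXPSPACE-complete. If $k$ is part of the input, the problem is TOWER-complete.*

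The proof of Theorem 1 shortens a long factor of a counterexample in two stages. First, an algebraic argument replaces the factor by a product of few powers, whose exponents may be large. Second, a combinatorial argument lowers these exponents to $N^{o(1)}$, where $N$ is the length of the outputs.

The first stage compares words by power sums of positions, as in work on reconstructing words from subsequences [17]. It also uses a dimension argument familiar from the computation of Zariski closures [9]. The second stage iterates an idea of Robson [20] for separating words. The surrounding induction on rank, and the rewriting of paths into short cycles at one vertex, are adapted from the length bound of Bumpus et al. [5] for finite matrix semigroups, which builds on Hrushovski et al. [16].

Section 2 fixes the model, Section 3 proves Theorem 1, and Section 4 derives Theorem 2.

## 2 Preliminaries

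Logarithms are to base 2. Graphs are finite and directed and may have parallel edges. We regard a path as a word of edges, and a *cycle* is any closed path.

#### Pebble Transducers

A *$k$-pebble transducer* is a deterministic finite-state machine with a head on the tape ${\vdash}w{\dashv}$. The pebbles on the tape are always $1,\dots,j$ for some $j\le k$. This number is the *level*, and it is determined by the state.

A step depends on the state, the letter under the head and the set of pebbles under the head. It changes the state, and it may move the head by one position, drop pebble $j+1$ at the head, or lift pebble $j$ if that pebble is under the head. Some states are *emitting*: each visit to such a state outputs a letter determined by the state.

The run starts on $\vdash$ at level 0. If it reaches a final state, which happens only on $\dashv$ and at level 0, then $f(w)$ is the word that was output. Otherwise $f(w)$ is undefined. We assume that every output ends with a letter $\#$ that occurs nowhere else in it. These conventions on levels and outputs cost only a polynomial increase in size. A *pebble automaton* has no output, and its final states are accepting or rejecting.

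We describe a configuration by its state and $k+1$ *marks*, namely the positions of the head and of the pebbles. A pebble that is not on the tape is recorded at the head. A terminating run repeats no configuration, so with $n$ states we have
$$|f(w)|\le n\,(|w|+2)^{k+1}. \tag{1}$$

#### Behaviours

A *2DFA* is an automaton without pebbles. We let it announce its answer by the state in which it leaves the tape on the right.

The *behaviour* $\beta(u)$ of a nonempty word $u$ is a partial map [23]. Given the side and the state in which the head enters $u$, it returns the side and the state in which the head first leaves $u$. With an identity $\beta(\varepsilon)$ adjoined, the behaviours of an $m$-state 2DFA form a monoid of size $2^{O(m^2)}$, and $\beta$ is a morphism. The answer depends only on the behaviour of the tape.

#### Presentations

A *presentation* of two $k$-pebble transducers $f,g$ consists of a graph $G$ and a 2DFA $\mathcal D$ with the following properties.

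- The graph $G$ has a source and a target, and its edges are labelled by tape letters. Its source–target paths correspond bijectively, through their labels, to the tapes on which both $f$ and $g$ are defined.
- The automaton $\mathcal D$ reads such a path, on which the marks of two configurations $\kappa',\kappa$ of the same transducer have been placed. Its initial state depends on the states of $\kappa'$ and $\kappa$. It accepts if and only if both configurations occur in the run and $\kappa'$ occurs no later than $\kappa$.

To construct presentations we use three results of Dartois et al. [8, Theorems 1–3 and the remark before Theorem 1]. A deterministic or co-deterministic one-way transducer with $r$ states has an equivalent reversible two-way transducer with $O(r^2)$ states. Reversible two-way transducers can be composed by multiplying their numbers of states. The same bound holds for a reversible transducer followed by a 2DFA.

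**Lemma 3.** *A $j$-pebble automaton with $n$ states can be converted into a 2DFA with $\exp_j((2^jn)^{O(1)})$ states that accepts the same inputs and rejects the same inputs.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. A *call* is the part of a run from dropping pebble 1 to lifting it. A $(j-1)$-pebble automaton with $O(n)$ states can simulate a call if the position of pebble 1 is marked on the tape. So for all states $q,q'$, induction gives a 2DFA that tests whether the call made in state $q$ at the marked position returns in state $q'$. Let $M$ be the product of the behaviour monoids of these $n^2$ automata.

Annotate every tape position with the values in $M$ of the prefix before it and the suffix after it. The annotated letter determines the outcome of every call at that position. Hence the level-0 part of the run is a run of a 2DFA with $O(n)$ states on the annotated tape.

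The annotation is produced by composing a deterministic and a co-deterministic one-way transducer, each with $O(|M|)$ states. By [8] we obtain a 2DFA with $O(n)\cdot|M|^{O(1)}$ states. Thus each pebble costs one exponential of a polynomial, together with a constant factor in $n$. ∎

**Lemma 4.** *For $k\ge1$, any two $k$-pebble transducers with at most $n$ states have a presentation in which $G$ has $C$ vertices, $\mathcal D$ has $m$ states, and*
$$m+\log C\le\exp_{k-1}\big((2^kn)^{O(1)}\big).$$
*If their domains differ, then they differ on an input of length at most $C$.*

*Proof.* Take the monoid $M$ from the preceding proof, for both transducers together. Apart from the source and the target, a vertex of $G$ describes a boundary between two tape positions. It records the values in $M$ of the prefix and the suffix, and the behaviours of the two level-0 automata on the annotated prefix. Edges check that these data are updated correctly. An edge into the target also requires that both runs terminate. Requiring instead that exactly one run terminates proves the last claim.

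The automaton $\mathcal D$ simulates the level-0 run, reading the outcomes of calls from the edges, and watches for $\kappa'$ and $\kappa$. A call can contain one of them only if it is made at that configuration's mark for pebble 1. At such a call, $\mathcal D$ finds out which of $\kappa',\kappa$ the call contains and in which order, and then returns to the mark.

These questions are answered by $(k-1)$-pebble automata with $O(k^2n)$ states. They simulate the call and remember how far the current stack of pebbles agrees with those of $\kappa'$ and $\kappa$. Lemma 3 turns them into 2DFAs of the required size. ∎

## 3 Proof of Theorem 1

We prove a bound in terms of an arbitrary presentation. A *witness* is a source–target path of $G$ on whose tape the two outputs differ.

**Theorem 5.** *Let $f,g$ be $k$-pebble transducers with at most $n$ states, with a presentation in which $G$ has $C$ vertices and $\mathcal D$ has $m$ states. If $W$ is a shortest witness, then*
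$$\log|W|\le (k+n+m+\log C)^{O(1)}.$$

*Proof of Theorem 1.* If the domains differ, use the last claim of Lemma 4. Otherwise apply Theorem 5 to the presentation from Lemma 4. ∎

For the rest of this section fix $f,g,G,\mathcal D$ as in Theorem 5. We write $\mathrm{poly}$ for any quantity bounded by $(k+n+m+\log C)^{O(1)}$, with an absolute constant in the exponent.

### 3.1 Lowering Exponents

Call a map $\tau$ on words *$(c,q)$-periodic* if
$$\tau(uz^yv)=\tau(uz^{y+q}v)\qquad\text{for all words }u,z,v\text{ and all }y\ge c.$$
Call it *$\omega$-periodic* if it is $(\omega,\omega)$-periodic. We first show that a map with a small period can tell two given words apart.

**Lemma 6.** *Let $U,V$ be words of length at most $N$, where $N\ge16$, neither of which is a prefix of the other. There is an $\omega$-periodic map $\tau$ with $\tau(U)\ne\tau(V)$ and $\log\omega=O((\log N)^{2/3})$.*

*Proof.* Put $d=\lceil2^{\sqrt{\log N}}\rceil$. By Chebyshev's estimate there is $P=O(\log N)$ such that every integer in $[1,N]$ has a non-divisor in $[2,P]$. Let $i$ be the first position with $U_i\ne V_i$.

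If $i\le2d$, truncation to the first $2d$ letters separates $U$ from $V$. This map is $(2d,1)$-periodic.

Suppose that $i>2d$, and let $\pi=U_{i-2d}\cdots U_{i-1}$. If $\pi U_i$ had a period $e\le d$ and $\pi V_i$ had a period $e'\le d$, then
$$U_i=U_{i-e}=U_{i-e-e'}=U_{i-e'}=V_i .$$
So by symmetry we may assume that $\sigma=\pi U_i$ has no period at most $d$. Any two occurrences of $\sigma$ in a word then end more than $d$ positions apart.

If $\sigma$ has an occurrence in $V$ that ends after position $i$, let $i'$ be the end of the first one, and choose $p\le P$ not dividing $i'-i$. Otherwise put $p=2$. Let $\theta$ map a word to the list of end positions of the occurrences of $\sigma$, taken modulo $p$, followed by an end symbol.

The words $\theta(U)$ and $\theta(V)$ have length at most $N$. They agree on the occurrences that end before $i$ and differ in the next entry. Hence their first mismatch is at a position at most $i/d$.

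The map $\theta$ can be computed from left to right, remembering the last $2d$ letters and the position modulo $p$. After $uz^{2d}$ has been read, reading $z^p$ restores this memory. So for $0\le e<p$ we have
$$\theta(uz^{2d+pj+e}v)=u'(z')^jv',$$
where $u',z',v'$ do not depend on $j$. Therefore, if $\tau'$ is $(c,q)$-periodic, then $\tau'\circ\theta$ is $(2d+pc,\,pq)$-periodic.

Repeat the construction on $\theta(U),\theta(V)$, keeping $d$ and $P$. After $r\le\sqrt{\log N}$ rounds the first mismatch is at a position at most $2d$. The resulting separating map is $(c,q)$-periodic with $c\le4dP^r$ and $q\le P^r$. Take $\omega=cq$. Then $\log\omega=O(\sqrt{\log N}\,\log\log N)$. ∎

Periodicity passes from the outputs of a pebble transducer to its inputs. Below we treat "undefined" as one more value.

**Lemma 7.** *If $\tau$ is $\omega$-periodic, then $\tau\circ f$ and $\tau\circ g$ are $\Omega$-periodic for $\Omega=(4\omega\,(2n)!)^{k+1}$.*

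*Proof.* Identify output words $U,V$ if $\tau(uUv)=\tau(uVv)$ for all $u,v$. The quotient monoid $S$ satisfies $s^\omega=s^{2\omega}$ for all $s\in S$. Put $\Lambda=2\omega\,(2n)!$.

Consider first a two-way machine with at most $n$ states that emits an element of $S$ at each step. We claim that for $y\ge\Lambda$, entering $z^y$ has the same effect as entering $z^{y+\Lambda}$. That is, either the machine leaves neither word, or it leaves both on the same side, in the same state, having emitted the same product.

By symmetry, let it enter from the left, and consider its run on the infinite word $zzz\cdots$. If this run never reaches copy $2n+2$ of $z$, the claim is clear.

Otherwise record the state and the direction each time the head enters a copy. Each record determines the next one and the product emitted in between. So the records are ultimately periodic, with preperiod and period together at most $2n$. One period moves the head by $\delta$ copies, and $1\le\delta\le2n$ because copy $2n+2$ is reached.

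For $y>2n$, adding $\delta$ copies to $z^y$ therefore inserts one more period into the run. For $y\ge\Lambda\ge2n(\omega+1)$ the run already contains at least $\omega$ periods. As $\Lambda/\delta$ is a multiple of $\omega$, the claim follows.

Now let a *$j$-call* be a computation from dropping pebble $j$ to lifting it, and let a $0$-call be the whole run. Its *result* consists of its last state and its output in $S$, and is undefined if it does not end. Put $\Omega_j=(2\Lambda)^{k+1-j}$. We show the following by downward induction on $j$:

> If $y\ge\Omega_j$ and a factor $z^y$ of the input carries none of the pebbles $1,\dots,j$, then replacing it by $z^{y+\Omega_j}$ does not change the result of any $j$-call.

For $j=k+1$ there is nothing to prove. Let $j\le k$ and $u=z^{\Omega_{j+1}}$. Annotate each position with the results of the $(j+1)$-calls that can be made there. A $j$-call then becomes a run of a two-way machine as above on the annotated tape.

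By induction, a $(j+1)$-call cannot distinguish a pebble-free factor $u^a$ with $a\ge1$ from $u$. So if the tape contains $u^y$ with $y\ge2$, the annotated tape has the form $v_0v_1^{\,y-2}v_2$, where $v_0,v_1,v_2$ do not depend on $y$. By the claim, $u^y$ can be replaced by $u^{y+\Lambda}$ whenever $y\ge\Lambda+2$. Since $2\Lambda\ge\Lambda+2$, the induction is complete. ∎

### 3.2 The Constant-Rank Case

Let $u$ be a nonempty word of edges of $G$. Write $\overrightarrow Q(u)$ for the set of states in which $\mathcal D$ can first leave $u$ on the right after entering it on the left. Define $\overleftarrow Q(u)$ symmetrically. The *rank* of $u$ is
$$\operatorname{rk}u=|\overrightarrow Q(u)|+|\overleftarrow Q(u)|\le2m .$$
The goal of this subsection is the following bound.

**Proposition 8.** *Let $W=W_0a_1\cdots a_tW_1$ be a shortest witness. Suppose that the words $a_i$ are nonempty, have the same length, and satisfy $\operatorname{rk}a_i=\operatorname{rk}(a_1\cdots a_t)$. Then*
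$$\log t\le\mathrm{poly}\cdot(\log|W|)^{2/3}.$$

Fix such a factorisation with $t\ge2$. We begin by arranging its factors in a small graph.

**Lemma 9.** *If $v$ is a nonempty factor of $u$, then $\operatorname{rk}u\le\operatorname{rk}v$. Moreover, there is a graph $H$ with $2^{\mathrm{poly}}$ vertices and $t$ edges, labelled $W_0a_1,\,a_2,\dots,a_{t-1},\,a_tW_1$, such that:*

1. *in this order, the edges form a path from a source without incoming edges to a target without outgoing edges;*
2. *every source–target path of $H$ spells a source–target path of $G$;*
3. *the behaviour of the word spelled by a nonempty path that avoids the source and the target depends only on the endpoints of the path.*

*Proof.* Say that $q\in\overrightarrow Q(v)$ *escapes* if the run that has just left $v$ on the right in state $q$ goes on to leave $u$ on the right, without ever moving to the left of $v$. Call the state in which it leaves $u$ the *name* of $q$.

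A run that crosses $u$ from left to right enters $v$ from the left for a last time, and then leaves $v$ in an escaping state. So every element of $\overrightarrow Q(u)$ is a name, and $|\overrightarrow Q(u)|\le|\overrightarrow Q(v)|$. If equality holds, then all states of $\overrightarrow Q(v)$ escape and naming is a bijection onto $\overrightarrow Q(u)$. The same applies in the other direction.

Now take $u=a_1\cdots a_t$. Colour the boundary between $a_i$ and $a_{i+1}$ by the vertex of $G$ at that boundary, the behaviours $\beta(a_i)$ and $\beta(a_{i+1})$, and the naming bijections of both words in both directions. Obtain $H$ from the path in item 1 by identifying boundaries of equal colour. Items 1 and 2 are immediate.

Suppose that an edge labelled $a_i$ is followed in $H$ by one labelled $a_j$. Then $a_j$ has the same behaviour and bijections as $a_{i+1}$. So a run that leaves $a_i$ on the right in a state of $\overrightarrow Q(a_i)$ stays within $a_ia_j$ until it leaves $a_j$ on the right, in the state with the same name.

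Hence a run that crosses the first edge of a path crosses the whole path and keeps its name. The same holds from right to left. The behaviour of the path is thus determined by the behaviours and bijections of its first and last edges, and its endpoints record these. ∎

We call the source–target paths of $H$ *inputs*, and write $f(x),g(x)$ for the outputs on an input $x$. For an output letter $b$ and $\nu\in\mathbb N$, define
$$s(x)=\sum_{i:\,f(x)_i=b}i^\nu\;-\sum_{i:\,g(x)_i=b}i^\nu . \tag{2}$$
For an emitting configuration $\kappa$, let $\operatorname{pos}(\kappa)$ be the number of emitting configurations $\kappa'$ such that $\mathcal D$ accepts the pair $\kappa',\kappa$. Then $s(x)$ is a signed sum of the numbers $\operatorname{pos}(\kappa)^\nu$, taken over the configurations $\kappa$ that occur in the two runs and emit $b$.

Put $K=4\cdot3^{2k+2}$. Let $\hat H$ be the graph whose vertices are the paths of length $K$ in $H$ and whose edges are the paths of length $K+1$, each leading from its prefix to its suffix. Paths $x$ of length at least $K$ in $H$ correspond bijectively to paths $\hat x$ in $\hat H$. We write $\binom{\hat x}{z}$ for the number of occurrences of $z$ as a subsequence of $\hat x$.

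The point of the next lemma is that $K$ does not depend on $\nu$.

**Lemma 10.** *On the inputs of length at least $K$ with prescribed first $K$ and last $K$ edges, $s(x)$ is a rational linear combination of the functions $\binom{\hat x}{z}$.*

*Proof.* Write $x=x_1\cdots x_\ell$, and let $x_i$ be a dummy symbol for $i\notin[1,\ell]$. For a radius $R$, the *block* at $i$ is $x_{i-R}\cdots x_{i+R}$. For a word $z$ of blocks and $1\le i\le\ell+1$, let $c_z(i)$ count the occurrences of $z$ as a subsequence of the blocks at $1,\dots,i-1$.

Consider functions of $x$ and of variables $i_1,\dots,i_r\in[1,\ell]$. Let $\mathcal F(R,r)$ be the $\mathbb Q$-algebra generated by
$$[x_{i+c}=e],\qquad[i+c\le j],\qquad c_z(i),$$
where $i,j\in\{1,\ell+1,i_1,\dots,i_r\}$ and $|c|\le R$. Brackets denote indicator functions. These algebras increase with $R$. We claim that
$$F\in\mathcal F(R,r)\quad\Longrightarrow\quad\sum_{i_r=1}^{\ell}F\in\mathcal F(2R+2,\,r-1). \tag{3}$$

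It suffices to treat a product of generators, and factors without $i_r$ can be taken out of the sum. A product of subsequence counts of one word is a linear combination of subsequence counts [18, Chapter 6]. So we may assume that exactly one factor $c_z(i_r)$ occurs. The tests on edges combine into a function $\psi$ of the block at $i_r$.

The comparisons confine $i_r$ to an interval $[a,a')$. Here $a$ is a maximum and $a'$ is a minimum of expressions $i+c$ with $|c|\le R+1$. Comparisons with offsets at most $2R+2$ determine which expressions attain these extrema, and whether $a<a'$. In each case with $a<a'$ the sum equals
$$\sum_{\text{blocks }B}\psi(B)\,\big(c_{zB}(a')-c_{zB}(a)\big).$$

Appending one block changes the subsequence counts up to a given length by an invertible linear map. So the counts at $i+c$ are linear combinations of the counts at $i$, with coefficients determined by the edges within distance $2R+1$ of $i$. This proves (3).

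Now fix the states of two configurations $\kappa',\kappa$ and the offsets of their marks within edge labels. Let $i_1,\dots,i_{2k+2}$ be the indices of the edges that carry the marks. By Lemma 9(3), the answer of $\mathcal D$ depends only on these edges, on the relative order of $1,i_1,\dots,i_{2k+2},\ell$, and on which of these indices are consecutive. Hence the answer belongs to $\mathcal F(2,2k+2)$.

Summing over the states, offsets and indices of $\kappa'$ gives $\operatorname{pos}(\kappa)$. Raising to the power $\nu$ and multiplying by the indicator that $\kappa$ occurs does not increase the radius. Summing over $\kappa$ gives $s$. We have used (3) $2k+2$ times, so $s\in\mathcal F(K/2,0)$.

On the inputs under consideration, all generators of $\mathcal F(K/2,0)$ are constant except the counts $c_z(\ell+1)$. Finally, the sequence of blocks is $\hat x$ with $K/2$ fixed blocks added at each end. ∎

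From now on assume that $t\ge K$, and consider only inputs with the same first and last $K$ edges as the input that spells $W$. We identify $x$ with $\hat x$.

Take a noncommuting variable $X_e$ for each edge $e$ of $\hat H$. Let $\mathbb A$ be the algebra of rational polynomials in these variables, modulo all monomials longer than the words $z$ needed in Lemma 10. Define a morphism $\rho$ by $\rho(e)=1+X_e$. The coefficients of $\rho(x)$ are the subsequence counts of $x$. Hence
$$s(x)=\lambda(\rho(x))$$
for a linear form $\lambda$ on the finite-dimensional algebra $\mathbb A$.

For every path $z$ the element $\rho(z)-1$ is nilpotent. So $\rho(z)^{-1}$ is a polynomial in $\rho(z)$, and $\rho(z)^y$ is a polynomial function of $y$.

The dimension of $\mathbb A$ depends on $\nu$. To get a bound that does not, we use a coarser invariant. For a word $u$ of edges of $G$, its *profile* $\mu(u)$ lists one number for each subset of the $k+1$ marks of $\kappa'$ and each behaviour of $\mathcal D$. This is the number of ways to place those marks on $u$ so that the marked word has that behaviour.

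The profile determines $\beta(u)$, and $\mu(uv)$ is determined by $\mu(u)$ and $\mu(v)$. Words of length at most $Y$ have at most $(Y+1)^\gamma$ profiles, for some $\gamma=2^{\mathrm{poly}}$ independent of $Y$. An edge of $\hat H$ spells the label of its last $H$-edge, so cycles of $\hat H$ have profiles too.

For the next two lemmas, let $pq$ be an input. Let $\Gamma$ be a set of cycles of $\hat H$ at the vertex where $p$ ends, and suppose that $\Gamma$ contains the empty cycle. Put
$$\mathbb B=\operatorname{span}\rho(\Gamma^*),\qquad I=\operatorname{span}\{\rho(z)-\rho(z'):z,z'\in\Gamma^*,\ \mu(z)=\mu(z')\}.$$
Then $I$ is an ideal of the algebra $\mathbb B$. Define $\lambda'(a)=\lambda(\rho(p)\,a\,\rho(q))$ for $a\in\mathbb B$.

**Lemma 11.** *The form $\lambda'$ vanishes on $I^{k+2}$.*

*Proof.* Let $z_{j,0},z_{j,1}\in\Gamma^*$ have equal profiles, for $1\le j\le k+2$. We must show that
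$$\sum_{\epsilon\in\{0,1\}^{k+2}}(-1)^{\epsilon_1+\dots+\epsilon_{k+2}}\;s(p\,z_{1,\epsilon_1}\cdots z_{k+2,\epsilon_{k+2}}\,q)=0 .$$
Expand the left side as a sum over pairs $(\epsilon,\kappa)$. Since $\kappa$ has only $k+1$ marks, some factor $z_{j,\epsilon_j}$ carries none of them. Take the least such $j$ and flip $\epsilon_j$, keeping the marks of $\kappa$ in their places within the other factors.

The two versions of the factor have the same behaviour, so $\kappa$ still occurs in the run. The number $\operatorname{pos}(\kappa)$ is also unchanged. To see this, group the configurations $\kappa'$ by their state, the set of their marks inside the factor, the places of their other marks, and the behaviour of the marked factor. The answer of $\mathcal D$ depends only on the group, and equality of profiles says that each group keeps its size.

The flip is therefore a sign-reversing involution on the terms of the sum. ∎

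It follows that a few powers suffice to keep $s$ nonzero.

**Lemma 12.** *If $s(pzq)\ne0$ for some $z\in\Gamma^*$, then this holds for some $z$ that is a product of at most $(k+2)(\gamma+1)$ powers of elements of $\Gamma$.*

*Proof.* We choose $z_1,z_2,\ldots\in\Gamma$ one after another. Let $Z_j$ be the Zariski closure of the image of $z_1^*\cdots z_j^*$ in $(\mathbb B/I)\otimes\mathbb C$, with $Z_0=\{1\}$. This set is irreducible, because the image has a polynomial parametrisation by $\mathbb N^j$. If $Z_j\rho(z)\not\subseteq Z_j$ for some $z\in\Gamma$, put $z_{j+1}=z$. Then $Z_{j+1}\supsetneq Z_j$. Hence $\dim Z_j\ge j$ for as long as the process continues.

We claim that $j\le\gamma$. The parametrisation of $Z_j$ has $j$ algebraically independent coordinates $\varphi_1,\dots,\varphi_j$, say of degree at most $D$. The exponent vectors in the grid $\{0,\dots,eD\}^j$ give words of length $O(e)$ as $e\to\infty$. These words have $O(e^\gamma)$ profiles, so $\varphi=(\varphi_1,\dots,\varphi_j)$ takes $O(e^\gamma)$ values on the grid.

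If it took fewer than $\binom{e+j}{j}$ values, a nonzero polynomial $F$ of degree at most $e$ would vanish on all of them. Then $F\circ\varphi$ would be a nonzero polynomial of degree at most $eD$ vanishing on the grid, which is impossible. So $\binom{e+j}{j}=O(e^\gamma)$, and $j\le\gamma$.

When the process stops, $Z_j$ contains the image of all of $\Gamma^*$. Put $\Pi=z_1^*\cdots z_j^*$ and $E=\operatorname{span}\rho(\Pi)$. Linear subspaces are Zariski closed, so $\mathbb B=E+I$.

Let $J=I\cap\operatorname{span}\rho(\Pi\Gamma)$. Then $E\rho(z)\subseteq E+J$ for every $z\in\Gamma$. So $E+J\mathbb B$ is a right ideal containing $1$, and it equals $\mathbb B$. Substituting this equality into itself gives
$$\mathbb B=E+JE+\dots+J^{k+1}E+I^{k+2}.$$
By Lemma 11, $\lambda'$ is nonzero on $J^iE$ for some $i\le k+1$. This space lies in the span of $\rho((\Pi\Gamma)^{k+1}\Pi)$. ∎

We now combine the two stages.

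*Proof of Proposition 8.* The case $t<K$ is trivial. Let $x$ be the input that spells $W$. By (1), its two outputs have length at most $N=n|W|^{k+1}$. For some letter $b$, the sets of positions that carry $b$ in the two outputs differ. Since Vandermonde matrices are invertible, we can choose $\nu<N$ in (2) so that $s(x)\ne0$.

Let $h$ be the number of vertices of $H$. A path visits each strongly connected component of $H$ in at most one stretch. So $\hat x$ consists of at most $h$ segments, each arising from a path inside one component, and at most $h(K+1)$ further edges. Any two vertices of one segment are joined in $\hat H$, in both directions, by paths of length at most $h+K$.

Consider a segment $x'$ from $o$ to $o'$. For each of its vertices $v$ choose such paths $p_v$ from $o$ to $v$ and $q_v$ from $v$ to $o$, with $p_o$ empty. Let $\Gamma$ consist of the cycles at $o$ of length at most $2(h+K)+1$. For an edge $e$ of the segment, leading from $u$ to $v$, we have
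$$\rho(p_u)\,\rho(e)\,\rho(p_v)^{-1}=\rho(p_u\,e\,q_v)\,\rho(p_vq_v)^{-1}\in\mathbb B .$$
Multiplying along the segment gives $\rho(x')\in\mathbb B\,\rho(p_{o'})$. By linearity we can replace $x'$ by $z\,p_{o'}$ for some $z\in\Gamma^*$ and keep $s$ nonzero. By Lemma 12 we can take $z$ to be a product of $2^{\mathrm{poly}}$ powers of elements of $\Gamma$.

Treating the segments one after another, we obtain a family of inputs
$$x(y)=u_0z_1^{y_1}u_1\cdots z_r^{y_r}u_r\qquad(y\in\mathbb N^r).$$
The paths $u_i,z_i$ have total length $2^{\mathrm{poly}}$, and $s(x(y))$ is a nonzero polynomial in $y$. By (1), this polynomial is $O(\|y\|^{(k+1)(\nu+1)})$ as $\|y\|\to\infty$ in $\mathbb N^r$, so its degree is at most $(k+1)N$. It is therefore nonzero at some $y$ whose entries are at most $(k+1)N$.

For this $y$ the two outputs differ, and the logarithms of their lengths are at most $\mathrm{poly}\cdot\log|W|$. Neither is a prefix of the other, because of the final letter $\#$. Lemmas 6 and 7 give a map $\tau$ that separates them, such that $\tau\circ f$ and $\tau\circ g$ are $\Omega$-periodic with
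$$\log\Omega\le\mathrm{poly}\cdot(\log|W|)^{2/3}.$$

Subtracting $\Omega$ from an exponent $y_i\ge2\Omega$ changes neither $\tau(f(x(y)))$ nor $\tau(g(x(y)))$. Hence some input with at most $2^{\mathrm{poly}}\,\Omega$ edges spells a witness. Apart from the first and the last, all edges of $H$ have labels of the same length. As $W$ is a shortest witness, $t\le2^{\mathrm{poly}}\,\Omega$. ∎

### 3.3 The General Case

It remains to apply Proposition 8 once for each value of the rank.

*Proof of Theorem 5.* Let $T$ be the upper bound on $t$ from Proposition 8. Let $\ell_r$ be the greatest length of a nonempty factor of $W$ of rank at least $r$, or $0$ if there is none. Then $\ell_0=|W|$ and $\ell_{2m+1}=0$.

Take a factor of length $\ell_r$ and rank at least $r$. Cut it into $t$ pieces of length $\ell_{r+1}+1$ and a shorter remainder. Every nonempty product of consecutive pieces has rank at least $r$ by Lemma 9, and rank at most $r$ by its length. So $t\le T$ by Proposition 8, and
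$$\ell_r+1\le(T+1)(\ell_{r+1}+1).$$
Consequently
$$\log|W|\le(2m+1)\log(T+1)\le\mathrm{poly}\cdot(\log|W|)^{2/3},$$
which gives $\log|W|\le\mathrm{poly}$. ∎

## 4 Algorithmic Consequences

The counterexamples from Theorem 1 are too long to be stored within the space claimed in Theorem 2. We therefore guess them one letter at a time.

*Proof of Theorem 2.* The lower bounds are proved in Appendix A. If $k$ is part of the input, testing all words up to the bound of Theorem 1 takes time bounded by a tower of exponentials of linear height. So the problem is in TOWER (see [22] for this class).

Now fix $k\ge1$. Call a quantity *small* if it is at most $\exp_{k-1}$ of a polynomial in the size of the instance. By Savitch's theorem it suffices to recognise inequivalence in nondeterministic small space. A difference of domains is found by a search in the graph from the proof of Lemma 4, whose vertices have small descriptions.

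On the common domain, the outputs differ if and only if two configurations, one from each run, emit different letters at the same output position. Guess their states, and regard their marks as part of the input. Let $f'$ simulate $f$ on such a marked input, emit one symbol for each letter that $f$ emits up to and including its marked configuration, and terminate only if that configuration was met. Define $g'$ in the same way. These $k$-pebble transducers have polynomial size.

We must find a marked word $w$, no longer than the bound of Theorem 1, on which $f'$ and $g'$ are defined and $|f'(w)|=|g'(w)|$. By (1), all output lengths involved have a small number of bits.

We need a monoid morphism $\eta$ on tapes with one more mark, for pebble 1. Its value must determine the return state and the output length of every call of $f'$ and $g'$ at that mark. Its values must also be storable and multipliable in small space.

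- For $k=1$, take the behaviours of the calls, extended by the number of symbols emitted for each way of entering.
- For $k\ge2$, the return states are given by the monoid $M$ from the proof of Lemma 3. A call with a given first state is a $(k-1)$-pebble transducer. Apply Lemma 4 to two copies of it. Both the graph and the behaviour monoid of the resulting presentation have small size. Their product, with the state and marks of one configuration guessed along the way, is a nondeterministic automaton with one accepting run for each emitted symbol. Let $\eta$ record its matrices of path counts, modulo a power of two that exceeds all output lengths.

The algorithm guesses $w$ from left to right and counts its letters. It keeps the $\eta$-value of the prefix, and it guesses the $\eta$-value of the suffix. It checks the guesses for consistency at every step and at the end. So at each position it knows the return state and the output length of every call.

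With this information it maintains the behaviours of the two level-0 automata on the prefix, again extended by numbers of emitted symbols. At the end of the word it knows whether $f'(w)$ and $g'(w)$ are defined, and it can compare their lengths. ∎

## 5 Conclusion

We have shown that inequivalent $k$-pebble transducers differ on an input of $k$-fold exponential length. Comparing their outputs is therefore no harder than testing a $k$-pebble automaton for emptiness.

Two questions are left open. First, we have not optimised the polynomial in Theorem 1. For one pebble, it would be interesting to know whether counterexamples of length $2^{O(n\log n)}$ always exist. Second, the proof needs outputs of polynomial length. For outputs of exponential length, the period from Lemma 6 can exceed the length of the input. The method therefore gives no bound for general copyful streaming string transducers, or for the corresponding equivalence problem for HDT0L systems [7, 13]. We do not know whether these problems are primitive recursive.

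## A Lower Bounds

The lower bounds come from emptiness of pebble automata and are not new; see [14, 21]. Since conventions for counting pebbles vary, we include the argument for our model. It uses nested counters in the style of Stockmeyer [6].

**Proposition 13.** *Given $k,n\ge1$, a deterministic Turing machine $\mathcal M$ and an input of length at most $n$, one can construct a $k$-pebble automaton of size $2^{O(k)}(n+|\mathcal M|)^{O(1)}$ that always halts and accepts exactly the encodings of accepting computations of $\mathcal M$ on that input in space $\exp_{k-1}(n)$.*

*Proof.* Put $t_j=\exp_j(n)$. A *$0$-block* is a sequence of $n$ digits. A *$(j+1)$-block* is a sequence of $t_{j+1}$ digits, each preceded by its *address*, which is the $j$-block whose digits give its index in binary. Each block is enclosed in brackets that indicate its level.

We describe a procedure $\mathrm{Scan}_j$ that uses $j+1$ pebbles. It starts and ends at a $j$-block $B$. It reads, in order, the pairs of digits with equal index in $B$ and in a second $j$-block $B'$. The block $B'$ either carries a pebble already or is the next $j$-block after $B$.

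- $\mathrm{Scan}_0$ drops a pebble on $B$ and moves back and forth between the blocks, keeping the index in its state.
- $\mathrm{Scan}_{j+1}$ drops a pebble on each address of $B$ in turn. It walks through the addresses of $B'$ and compares each with the pebbled one, using $\mathrm{Scan}_j$. At the matching address it reads the digit, returns to the pebble and lifts it.

A finite automaton reading these pairs can test equality, binary increment, or one step of $\mathcal M$. So the format of blocks can be verified level by level: addresses must start at zero, increase by one and end with all ones.

Encode a computation as a sequence of $(k-1)$-blocks whose digits are the symbols of successive configurations. Consecutive blocks are checked by $\mathrm{Scan}_{k-1}$. The initial and accepting configurations are checked directly. ∎

Let a transducer output $1$ if this automaton accepts and $0$ otherwise. It is equivalent to the transducer with constant output $0$ if and only if $\mathcal M$ does not accept within the space bound. For fixed $k$ this proves $(k-1)$-EXPSPACE-hardness. Taking $k=n+1$ proves TOWER-hardness under elementary reductions.

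Finally, let $\mathcal M$ count in binary through its whole work space before it accepts. Then the shortest input on which the two transducers differ has length at least $\exp_k(n)$. So the number of exponentials in Theorem 1 is optimal.
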